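\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\SO{{\rm SO}}
\def\Sel{{\rm Sel}}
\def\Stab{{\rm Stab}}
\def\Vol{{\rm Vol}}
\def\Orb{{\rm Orb}}
\def\ord{\operatorname{ord}}
\def\OO{{\mathcal O}}
\def\RR{{\mathcal R}}
\def\VV{{\mathcal V}}
\def\x{{\mathbf x}}
\def\e{{\epsilon}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Counting $3$-Selmer elements with a secondary term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sum of $|\Sel_3(E)|$ over the elliptic curves $E/\Q$ of height less than $X$ exceeds the Bhargava--Shankar main term by $cX^{3/4}\log X+O(X^{3/4})$, for an explicit constant $c>0$. In particular, the average size of the $3$-Selmer group tends to $4$ from above.
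\end{abstract}

\section{Introduction}
When elliptic curves over $\Q$ are ordered by height, the average size of the $n$-Selmer group is $3,4,7,6$ for $n=2,3,4,5$. These are theorems of Bhargava and Shankar (see \cite{BS2}, \cite{BS3}, \cite{BS4}, \cite{BS5}). There are about $X^{5/6}$ curves of height less than $X$, and in each case the Selmer elements are counted with an error of $o(X^{5/6})$. The data of \cite{data} suggest that convergence to such averages is slow, and one would like to know the true size of the error. For $n=2$, Shankar and Taniguchi \cite{ST} proved that there is a secondary term of the shape $CX^{3/4}$. For $n=3$, as far as we know, not even a power saving was available.

In this paper we determine the error asymptotically for $n=3$. Every elliptic curve over $\Q$ has a unique equation $E_{A,B}:y^2=x^3+Ax+B$ with $A,B\in\Z$ such that no prime satisfies both $p^4\mid A$ and $p^6\mid B$. Its height is $H(A,B)=\max\{4|A|^3,27B^2\}$.

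\begin{theorem}\label{main}
Let ${\mathcal E}_X$ be the set of elliptic curves over $\Q$ of height less than $X$. Then
$$\sum_{E\in{\mathcal E}_X}|\Sel_3(E)|=4\,|{\mathcal E}_X|+\frac{\overline\Omega}{\pi^2\zeta(9)}X^{\frac34}\log X+O(X^{\frac34}),$$
where
$$\overline\Omega=\int_{H(A,B)<1}\Big(\int_{E_{A,B}(\R)}\Big|\frac{dx}{2y}\Big|\Big)\,dA\,dB.$$
\end{theorem}

Thus the average of $|\Sel_3(E)|$ over ${\mathcal E}_X$ is larger than $4$ for all large $X$, by an amount of exact order $X^{-1/12}\log X$. The logarithm has no counterpart for $n=2$.

\subsection{Sketch of the proof}
Selmer elements correspond to locally soluble $\PGL_3(\Q)$-orbits of ternary cubic forms. Put $\lambda=X^{1/12}$. The main term then has order $\lambda^{10}$, and we must count to within $O(\lambda^9)$, which is the number of lattice points on one face of a cube of side $\lambda$. In particular, we cannot afford to lose a factor of $\lambda^\e$ at this scale.

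One usually passes from integral to rational orbits by weighting a form by the reciprocal of its number of integral models. This weight is not periodic. In the case $n=2$, it is approximated in \cite{ST} by periodic functions. We replace it instead. The $p$-adic models of a cubic span a complex of Euler characteristic $1$ in the Bruhat--Tits building of $\PGL_3(\Q_p)$. Counting vertices, edges and triangles with signs, and correcting for insoluble and non-minimal cubics, gives an exact weight which for $p\geq5$ is defined modulo $p^3$. It is moreover a short linear combination of characteristic functions of lattice cosets, and this lets us sum it for moduli slightly larger than $\lambda$. The geometric sieve handles the remaining moduli.

We count by slicing along the coefficients that become small in the cusp, as in \cite{BST}, \cite{SSSV} and \cite{ST}. The forms fall into four parts, according to which of these coefficients vanish. The first and last parts give the main term. The first three parts contribute to the coefficient of $\lambda^9\log\lambda$ in the ratio $-1:2:1$. The two positive contributions come from cubics with a rational point at $(1:0:0)$.\footnote{The integral that bounds the lattice point error in \S2.2 of the arXiv version of \cite{BS3}, recorded there as $O(X^{3/4})$, likewise has order $X^{3/4}\log X$. This does not affect the results of that paper.}

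Our weight is modelled on the Euler--Poincar\'e functions of Kottwitz \cite{Ko}. Minimal models of genus one curves were counted by Sadek \cite{Sa}, and models of hypersurfaces are studied through buildings in \cite{SW}.

\subsection{Outline of the paper}
In \S2 we recall the parametrization and the averaging method of \cite{BS3}, and prove two lemmas on lattice points. The periodic weights are constructed in \S3. In \S4 we count orbits with a secondary term, uniformly in the modulus. In \S5 we sum over the moduli and evaluate the constant, which proves Theorem \ref{main}.

\section{Ternary cubic forms}

\subsection{Parametrizing Selmer elements}
Let $V$ be the space of ternary cubic forms $f=\sum a_{ijk}x^iy^jz^k$. The group $G=\PGL_3$ acts by $(g\cdot f)(\x)=\det(g)^{-1}f(\x g)$. We identify $G(\R)$ with $\SL_3(\R)$ and $\Gamma=G(\Z)$ with $\SL_3(\Z)$. There are invariants $A(f),B(f)$ of degrees $4,6$, which take the values $A,B$ on
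$$f_{A,B}=x^3+Axz^2+Bz^3-y^2z.$$
The polynomials $48A$, $864B$ and $\Delta=-16(4A^3+27B^2)$ have integer coefficients. We write $H(f)=H(A(f),B(f))$. A form is \emph{nonsingular} if $\Delta(f)\neq0$, and \emph{soluble} over a field if it has a nontrivial zero there.

\begin{theorem}[{\cite[\S3]{BS3}, \cite[Theorem 3.4]{CFS}}]\label{param}
Let $E=E_{A,B}$ be an elliptic curve over a field $K$ of characteristic $0$, and consider the forms in $V(K)$ with invariants $A,B$.
\begin{itemize}
\item[{\rm (a)}] Each has stabilizer $E(K)[3]$ in $G(K)$. The soluble $G(K)$-orbits are in bijection with $E(K)/3E(K)$.
\item[{\rm (b)}] If $K=\Q$, the everywhere locally soluble orbits are in bijection with $\Sel_3(E)$.
\item[{\rm (c)}] If $K=\Q_p$ and $A,B\in\Z_p$, every soluble orbit meets $V(\Z_p)$.
\end{itemize}
\end{theorem}

Over $\R$ every cubic is soluble, so there is one orbit for each nonsingular $(A,B)$, with stabilizer of order $3$.

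Let $U_p=\Z_p^2\setminus(p^4\Z_p\times p^6\Z_p)$. For nonsingular $f\in V(\Q_p)$, put $e_p(f)=1$ if $f$ is soluble and its invariants lie in $U_p$, and put $e_p(f)=0$ otherwise. By Theorem \ref{param},
\begin{equation}\label{sigma}
\Sigma(X):=\sum_{E\in{\mathcal E}_X}\frac{|\Sel_3(E)|}{|E(\Q)[3]|}=\sum_{\OO}\frac1{|\Stab\,\OO|}\prod_pe_p(\OO).
\end{equation}
Here and below, $\OO$ runs over the nonsingular $G(\Q)$-orbits of height less than $X$.

The denominators in \eqref{sigma} are harmless. A rational point of order $3$ has an integral $x$-coordinate $x_0\ll\lambda^2$ with $3x_0^4+6Ax_0^2+12Bx_0=A^2$. So only $O(\lambda^6)$ curves have such a point, and for them descent by $3$-isogeny gives $|\Sel_3(E)|\ll X^\e$. It is therefore enough to estimate $\Sigma(X)$.

\subsection{Counting orbits}
Let $f\in V(\Q_p)$ be nonsingular. Taking the row span of a matrix identifies $G(\Z_p)\backslash G(\Q_p)$ with the set of homothety classes of lattices in $\Q_p^3$. We call the class of $g$ a \emph{model} of $f$ if $g\cdot f\in V(\Z_p)$. The number $n_p(f)$ of models is finite, because the orbit map of a nonsingular cubic is proper. For a $G(\Z_p)$-invariant function $\Theta_p$ on $V(\Z_p)$, extended by zero, set
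$$\Orb(\Theta_p,f)=\sum_{g\in G(\Z_p)\backslash G(\Q_p)}\Theta_p(g\cdot f).$$
Suppose that $\Theta=\prod_p\Theta_p$, where $\Theta_p=1$ on $V(\Z_p)$ for almost all $p$. Since $G$ has class number one,
\begin{equation}\label{locglob}
T(\Theta):=\sum_{\substack{f\in\Gamma\backslash V(\Z)\\ \Delta(f)\ne0,\ H(f)<X}}\frac{\Theta(f)}{|\Stab_\Gamma(f)|}
=\sum_{\OO}\frac{1}{|\Stab\,\OO|}\prod_p\Orb(\Theta_p,\OO).
\end{equation}

Let $\mu$ be the Haar measure giving $\Gamma\backslash G(\R)$ mass $1$. Fix a compact semialgebraic set $G_0=\SO_3(\R)G_0\subset G(\R)$ with nonempty interior. For nonsingular $f\in V(\R)$ with $H(f)<1$, put
$$\phi(f)=\frac{\#\{g\in G_0:g\cdot f_{A(f),B(f)}=f\}}{3\mu(G_0)},$$
and put $\phi=0$ elsewhere. Then $\phi$ is a constant times a sum of three characteristic functions of bounded $\SO_3(\R)$-invariant semialgebraic sets. Also $\int\phi(g\cdot f)d\mu=1$ for nonsingular $f$ with $H(f)<1$. Unfolding gives
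\begin{equation}\label{avg}
T(\Theta)=\int_{\Gamma\backslash G(\R)}\sum_{f\in V(\Z)}\Theta(f)\,\phi(\lambda^{-1}g^{-1}\cdot f)\,d\mu(g).
\end{equation}

We represent a coset by $g=n\,{\rm diag}(t_1,t_2,t_3)\,k$, with $n$ bounded, lower triangular and unipotent, and $k\in\SO_3(\R)$. We choose the first row to be a shortest vector of $\Z^3g$, and the second row to have a shortest nonzero projection orthogonal to it. Put $u=t_2/t_1$ and $w=t_3/t_2$. Then $u,w\gg1$, and the density of $(u,w)$ is $O((uw)^{-2}d^\times u\,d^\times w)$.

We need two exact forms of the measure. Both are normalized by Siegel's mean value theorem \cite{Si}, and involve the constant $c_0=2\pi/(3\zeta(3))$. The first is
\begin{equation}\label{meas1}
d\mu=3c_0\,t_1^2\,dt_1\,d\nu,\qquad 0<t_1<t_*.
\end{equation}
Here $\nu$ is a probability measure on the remaining data, namely the first column of $n$ and the projected lattice rescaled to covolume $1$. The bound $t_*$ is a function of these data. The range of $t_1$ is an interval because decreasing $t_1$ lengthens every vector independent of the first row, relative to that row. We have $t_*^3\asymp w^{-1}$, and $\log w$ is $\nu$-integrable. The second form is that, on the region $u,w\geq1$, the density of $(u,w)$ is exactly
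\begin{equation}\label{meas2}
\frac{\pi c_0}{\zeta(2)}\,(uw)^{-2}\,d^\times u\,d^\times w.
\end{equation}

The forms that contribute to \eqref{avg} satisfy $a_{ijk}\ll S_{ijk}:=\lambda t_1^it_2^jt_3^k$. These side lengths are as follows.
$$\begin{array}{c|ccccc|ccccc}
ijk&300&210&201&120&030&111&021&102&012&003\\ \hline
\rule{0pt}{3ex}S_{ijk}/\lambda&\frac1{u^2w}&\frac1{uw}&\frac1u&\frac1w&\frac uw&1&u&w&uw&uw^2
\end{array}$$
We call the first five coefficients \emph{short} and the last five \emph{long}. The long sides are always $\gg\lambda$.

\subsection{Counting lattice points}
In the following variant of Davenport's lemma, the error depends only on the coarser of two lattices.

\begin{lemma}\label{lattice}
Let $\RR\subset\prod_{i=1}^n[-S_i,S_i]$ be a measurable set meeting every line in $O(1)$ intervals, and let $S\ll\min S_i$. Let $\Lambda\subset\Lambda_0$ be sublattices of finite index in $\Z^n$, and suppose that $\Lambda_0$ contains $n$ independent vectors of length at most $W$. Then for every $\x\in\R^n$,
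$$|\RR\cap(\x+\Lambda)|=\frac{\Vol(\RR)}{[\Z^n:\Lambda]}+O\Big(\frac{S_1\cdots S_n}{[\Z^n:\Lambda_0]}\cdot\frac WS\Big(1+\frac WS\Big)^n\Big).$$
\end{lemma}

\begin{proof}
Let $b$ be one of the $n$ vectors. Consider the lines parallel to $b$ that meet both the box and $\x+\Lambda_0$. Each has at least $S/W$ points of $\x+\Lambda_0$ within distance $S+W$ of the box. There are $O(S_1\cdots S_n(1+W/S)^n/[\Z^n:\Lambda_0])$ such points in all, so the number of lines is bounded by the stated error term.

On each line, $\x+\Lambda$ is empty or an arithmetic progression. Translating $\x$ by a real multiple of $b$ therefore changes the count by $O(1)$ per line. Every translation is a sum of $n$ such translations. Hence the count differs by at most the error term from its mean over $\x$, which is the main term.
\end{proof}

We also need a form of the geometric sieve of Ekedahl \cite{Ek} and Bhargava \cite{geo}.

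\begin{lemma}\label{geosieve}
Let $Y\subset\A^n_\Z$ be defined by homogeneous polynomials, with $Y_\Q$ of codimension at least $2$. Let $Z$ be large, let $1\ll S\ll S_2,\dots,S_n$, and let $S_1,\dots,S_n\leq Z^{O(1)}$. Consider the $\x\in\Z^n$ with $|x_i|\le S_i$ and $x_1\neq0$ for which the product of the primes $p>Z$ with $\x\bmod p\in Y(\F_p)$ exceeds $S$. Their number is $O(S_1\cdots S_n/S)$.
\end{lemma}

\begin{proof}
For $2\le j\le n$ there are nonzero homogeneous $P_j\in\Z[x_1,\dots,x_{j-1}]$ and finite sets ${\mathcal Q}_j\subset\Z[x_1,\dots,x_j]$ with the following property. If $p$ is large and $\x\in Y(\F_p)$, then for some $j$ we have $P_j(\x)=0$, and $x_j$ is a root of a nonzero polynomial $Q(x_1,\dots,x_{j-1},\cdot)$ with $Q\in{\mathcal Q}_j$. To see this, let $P_n$ vanish on the projection of $Y$, and let ${\mathcal Q}_n$ consist of the equations of $Y$. The points over which all these equations vanish identically form a cone of codimension at least $2$ in $\A^{n-1}$, and we continue by induction.

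Since $x_1\ne0$ and the $P_j$ are homogeneous, only $O(S_1\cdots S_n/S)$ points have some $P_j(\x)=0$. For any other $\x$, assign an index $j$ as above to each of its primes, and let $m_j$ be the product of the primes with index $j$. Given $x_1,\dots,x_{j-1}$, there are $O(1)$ choices for $m_j$, because $P_j(\x)$ has $O(1)$ prime factors exceeding $Z$. There are then $O(1+S_j/m_j)$ choices for $x_j$. Summing over $x_n,\dots,x_1$ in turn gives
$$\sum_{\x}\prod_{j\ge2}\min(m_j,S)\ll S_1\cdots S_n.$$
Each summand is $\gg S$, since $\prod m_j>S$.
\end{proof}

\section{Constructing periodic weights}
In this section we construct a periodic function $\Phi_p$ with $\Orb(\Phi_p,f)=e_p(f)$.

\subsection{The complex of models}
For a line $\ell\subset\P^2(\F_p)$, let $V_\ell\subset V(\Z_p)$ be the lattice of forms whose reduction is divisible by $\ell$. For a point $P\in\ell$, let $V_{P,\ell}\subset V_\ell$ be the lattice of forms whose reduction is also singular at $P$, and which vanish modulo $p^2$ at the lifts of $P$. On $V(\Z_p)$ define
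$$\chi_p=1-\sum_\ell 1_{V_\ell}+\frac13\sum_{P\in\ell}1_{V_{P,\ell}},$$
where the last sum is over all flags.

Two classes of lattices are \emph{adjacent} if they have representatives with $pL\subsetneq L'\subsetneq L$. The sets of pairwise adjacent models of $f$ are the simplices of a finite complex.

\begin{lemma}\label{euler}
If $f$ is nonsingular and $n_p(f)>0$, then this complex is connected and $\Orb(\chi_p,f)=1$.
\end{lemma}

\begin{proof}
Suppose that $\Z_p^3$ is a model. The sublattice of index $p$ given by $\ell$ is a model if and only if $f\in V_\ell$. It and the sublattice of index $p^2$ given by $P$ are both models if and only if $f\in V_{P,\ell}$. Each edge arises in this way from exactly one of its ends, and each triangle from each of its three vertices. So $\Orb(\chi_p,f)$ is the Euler characteristic of the complex.

Fix a model $L_0$. Represent each class by its smallest member $L$ containing $L_0$, and call $[L:L_0]$ its level. A neighbour $L'$, with $pL\subsetneq L'\subsetneq L$, has smaller level if it contains $L^-:=L_0+pL$, and has larger level otherwise. If $L\neq L_0$, then $L^-$ is itself a neighbour of $L$.

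We claim that $L^-$ is a model whenever $L\ne L_0$ is. Choose coordinates with $L_0=\Z_p^3$ and $L=\bigoplus p^{d_r}\Z_p$, where $0=d_1\geq d_2\geq d_3$ and $d_3<0$. The lattice with exponents $(0,d_2,d_3)$ is a model if and only if
$$\ord a_{ijk}+(j-1)d_2+(k-1)d_3\geq0\quad\text{for all }ijk.$$
If $d_2=0$, then $L^-$ has exponents $(0,0,d_3+1)$, and the inequalities hold by convexity. If $d_2<0$, then $L^-$ has exponents $(0,d_2+1,d_3+1)$. For $j+k\geq2$, its inequality follows from the one for $L$. For $j+k\le1$, all three terms are nonnegative. This proves the claim, and connectedness follows.

Every simplex has a unique vertex $L$ of largest level. For $L\neq L_0$, adding or removing $L^-$ is a sign-reversing involution on the simplices with this top vertex. Only the simplex $\{L_0\}$ remains.
\end{proof}

\subsection{Insoluble cubics}
The case analysis below is close to those in \cite{CFS} and \cite{BCF}. Let $\tau\in\{0,1,2\}^3$. We say that $f$ has \emph{type} $\tau$ in given coordinates if
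\begin{itemize}
\item $3\ord a_{ijk}\geq i\tau_1+j\tau_2+k\tau_3$ for all $ijk$, and
\item for each entry $c$ of $\tau$, the restriction of $p^{-c}f$ to the variables with $\tau_r=c$ has no nontrivial zero modulo $p$.
\end{itemize}
Comparing the orders of the monomials, we see that in this case
\begin{equation}\label{norm}
\ord f(\x)=\min_r\,(3\ord x_r+\tau_r).
\end{equation}
Let $I_\tau$ be the set of forms having type $\tau$ in some basis of $\Z_p^3$, and put
$$\iota_p=1_{I_{000}}+1_{I_{001}}+1_{I_{002}}+\tfrac13\,1_{I_{012}}.$$

\begin{lemma}\label{insol}
Let $f$ be nonsingular. Then $\Orb(\iota_p,f)=1$ if $f$ is insoluble and $n_p(f)>0=n_p(f/p)$. Otherwise $\Orb(\iota_p,f)=0$.
\end{lemma}

\begin{proof}
Suppose first that $f$ has one of the four listed types. By \eqref{norm} it is insoluble, and $L_d=\{\x:\ord f(\x)\geq d\}$ is a lattice whose determinant has order
$$\sum_r\lceil(d-\tau_r)/3\rceil\geq d.$$
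A model of $f$ with determinant of order $d$ lies in $L_d$, and so equals $L_d$. Such a model of $f/p$ would lie in $L_{d+1}$, which is impossible.

Equality holds above only for $d\equiv0\pmod 3$ when $\tau=000$ or $001$. It holds for $d\equiv0,2$ when $\tau=002$, and for all $d$ when $\tau=012$. When it holds, the form on $L_d$ has type $(\tau_r-d\bmod3)_r$. By \eqref{norm}, a form determines its type up to order. So the second model of a form of type $002$ has the unlisted type $110$, while all three models of a form of type $012$ lie in $I_{012}$. In each case $\Orb(\iota_p,f)=1$.

It remains to show that an insoluble form can be brought to a listed type by $G(\Q_p)$ and scaling. Take an integral form $f$ in its class with $\ord\Delta$ minimal. Its reduction is nonzero and has no smooth $\F_p$-point. It is therefore a triple line or a product of three conjugate lines. If it is a product of three non-concurrent lines, then $f$ has type $000$.

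If the lines are concurrent, we may assume that $f$ reduces to an irreducible form in $x,y$. If $\ord a_{003}=1$, then $f$ has type $001$. Otherwise $p^{-2}f(px,py,z)$ is integral, has the same discriminant, and reduces to $z^2$ times a linear form. By insolubility and minimality, this linear form is a nonzero multiple of $z$. Then $f$ has type $002$.

Finally, suppose that $f$ reduces to a multiple of $x^3$. Then $p^{-1}f(px,y,z)$ is integral, has the same discriminant, and reduces to a form in $y,z$. Either we are in the previous case, or we may assume that this reduction is a nonzero multiple of $y^3$. Then $p^{-2}f(px,py,z)$ again reduces to $z^2$ times a linear form, which must be a nonzero multiple of $z$. This says that $f$ has type $012$.
\end{proof}

\subsection{The weights}\label{weights}
Put $\Phi_p'(f)=\chi_p(f)-\chi_p(f/p)-\iota_p(f)$. By Lemmas \ref{euler} and \ref{insol}, $\Orb(\Phi'_p,f)$ is $1$ if $f$ is soluble and $n_p(f)>0=n_p(f/p)$, and is $0$ otherwise. We define
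$$\Phi_p=\Phi'_p\quad(p\geq5),\qquad\Phi_p(f)=1_{U_p}(A(f),B(f))\sum_{j\geq0}\Phi'_p(f/p^j)\quad(p=2,3).$$
For $p\geq5$, a form with a model has integral invariants. Theorem \ref{param}(c) now gives, for all $p$,
\begin{equation}\label{exact}
\Orb(\Phi_p,f)=e_p(f).
\end{equation}
Each $\Phi_p$ is invariant under $G(\Z_p)$ and under scaling by $\Z_p^\times$. The functions $\Phi_2$ and $\Phi_3$ are periodic, since only boundedly many $j$ contribute when the invariants lie in $U_p$.

Now let $p\geq5$, and put $\Psi_p=\Phi_p-1$ on $V(\Z_p)$. This is a linear combination, with coefficients in $[-1,1]$, of characteristic functions of cosets of lattices containing $p^3V(\Z_p)$. We call these cosets \emph{pieces}. They are of two kinds.
\begin{itemize}
\item The pieces of the first kind are the $V_\ell$ and the $V_{P,\ell}$. Their reductions are subspaces of $V(\F_p)$, of codimension $4$ and $5$ respectively.
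\item A piece of the second kind lies in a single residue class $\bar f\in V(\F_p)$. There are $O(p^3)$ of these if $\bar f=0$, $O(p)$ if $\bar f$ is a triple line, $O(1)$ if $\bar f$ is a product of three conjugate lines, and none otherwise.
\end{itemize}
The pieces over $0$ come from $\chi_p(f/p)$. For $\iota_p$, note that having type $\tau$ depends on the basis only through the flag in $\F_p^3$ cut out by the lattices $L_d$. The form determines this flag. The residue $\bar f$ already determines it when $\tau\neq012$, and leaves $p+1$ choices when $\tau=012$. Given $\bar f$ and the flag, the forms of type $\tau$ make up a lattice coset with at most two smaller cosets removed.

Let $Y\subset V$ be the cone of geometrically reducible cubics, including $0$. Let $\kappa_p(\bar f)$ be the number of pieces whose reduction contains $\bar f$, so that $|\Psi_p(f)|\leq\kappa_p(\bar f)$. Then $\kappa_p$ is supported on $Y(\F_p)$. It is $O(1)$ on reduced cubics, $O(p)$ on nonzero cubics, and $O(p^3)$ at $0$.

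For a vector $s$ of short coefficients, put
$$\gamma_1(s)=\gcd(a_{300},a_{210},a_{201}),\qquad\gamma_2(s)=\gcd(a_{300},a_{210},a_{120},a_{030}).$$
Let $k_p(s)$ be the mean of $\kappa_p$ over the $p^5$ residues with short coefficients $s$. Write $P_0=(1:0:0)$.

\begin{lemma}\label{density}
We have $k_p(s)\ll1$ for all $s$. Moreover $k_p(s)\ll p^{-1}$ if $p\nmid\gamma_2$, and $k_p(s)\ll p^{-2}$ if $p\nmid\gamma_1\gamma_2$.
\end{lemma}

\begin{proof}
A nonreduced cubic is $\ell^2\ell'$ for linear forms $\ell,\ell'$. Of the residues considered, $O(p^3)$ are nonreduced if $p\mid\gamma_2$, and $O(p^2)$ are otherwise. The zero residue occurs only if $p\mid\gamma_2$. This proves the first bound.

Now let $p\nmid\gamma_2$, and work over $\overline\F_p$. A line dividing $\bar f$ passes through one of the at most three zeros of $\bar f$ on $z=0$. So it lies in one of at most three fixed pencils. If the line misses $P_0$, containing it imposes three independent conditions on the long coefficients, as the monomials $y^2z,yz^2,z^3$ show. If the line passes through $P_0$, it imposes two, as $xz^2,z^3$ show. In the latter case, if $p\nmid\gamma_1$, the line must be the tangent at $P_0$, which is determined by $s$.

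The reducible cubics with short coefficients $s$ thus form a variety of bounded degree. Its dimension is at most $4$, and at most $3$ if $p\nmid\gamma_1$. The other two bounds follow.
\end{proof}

The same count of dimensions over $\overline\Q$ shows that $Y$ meets each of the spaces $V$, $\{a_{300}=0\}$ and $\{a_{300}=a_{210}=0\}$ in codimension at least $2$.

\section{Slicing the cusp}
Fix $\eta=1/2000$ and $\delta=1/500$, and put $M=\lambda^{1+\eta}$. From now on $m$ denotes a squarefree integer prime to $6$, and
$$\Theta_m=\Phi_2\Phi_3\prod_{p\mid m}\Psi_p.$$
This function has a period $q\ll m^3$. Let $\rho_m(a)$ be its mean on the hyperplane $a_{300}=a$. Let $F(a)$ be the integral of $\phi$ over the real hyperplane $a_{300}=a$. The function $F$ is even, bounded and compactly supported. By Lemma \ref{density},
\begin{equation}\label{rho}
\rho_m(a)\ll m^{-2+\e}\quad\text{for all }a\in\Z.
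\end{equation}
The aim of this section is the following estimate.

\begin{proposition}\label{uniform}
There are constants $C_m\ll m^{-2+\e}$ such that, uniformly for $m\leq M$,
$$T(\Theta_m)=C_m\lambda^{10}+2c_0F(0)\rho_m(0)\,\lambda^9\log\lambda+O(\lambda^9m^{-1-\delta}).$$
\end{proposition}

A nonsingular form has $\gamma_1\gamma_2\neq0$, so it belongs to exactly one of the following parts.
$$\begin{array}{c|l|l|l|l}
i&\text{conditions}&\text{range }D_i&\VV_i&S\\ \hline
\rule{0pt}{2.5ex}1&a_{300}\neq0&u^2w\ll\lambda&\lambda^{10}&S_{210}\\
2&a_{300}=0,\ a_{210}\neq0&uw\ll\lambda&\lambda^9u^2w&S_{210}\\
3&a_{300}=a_{210}=0,\ a_{201}a_{120}\neq0&u,w\ll\lambda&\lambda^8u^3w^2&S_{120}\\
4&a_{300}=a_{210}=a_{120}=0,\ a_{201}a_{030}\neq0&&&
\end{array}$$
Let $N_i(g)$ be the contribution of part $i$ to the integrand in \eqref{avg}. For $i\le3$, it vanishes outside $D_i$. The quantity $\VV_i$ is the product of the sides of the coefficients that are not set to zero. On $D_i$ these sides are all $\gg1$. They are also $\gg S$, apart from $S_{300}$ when $i=1$ and $S_{201}$ when $i=3$. Direct integration gives, for fixed $\theta>0$,
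\begin{equation}\label{ints}
\int_{D_1}\frac{\VV_1}{S}\,d\mu\ll\lambda^9,\qquad\int_{D_i}\frac{\VV_i}{S^{\theta}}\,d\mu\ll\lambda^9\quad(i=2,3).
\end{equation}

We start with the upper bound
\begin{equation}\label{upper}
N_i(g)\ll\VV_i\,m^{-2+6\eta}\qquad(i\leq3).
\end{equation}
To prove it, fix $s$ and divide the long coefficients into classes modulo $m$. By Lemma \ref{density}, the sum over them is at most the product of the long sides times
$$O\big((1+m/\lambda)^5\,m^{-2+\e}(\gamma_1,m)(\gamma_2,m)^2\big).$$
Here $1+m/\lambda\ll m^\eta$. Now let $d$ and $d'$ divide $m$, and suppose that some $s$ in part $i$ has $d\mid\gamma_1$ and $d'\mid\gamma_2$. The nonvanishing conditions force $d\ll S_{201}$ and $d'\ll S_{120}\ll S_{030}$. So the proportion of such $s$ is $O(d^{-1}d'^{-2})$. Summing over $d$ and $d'$ gives \eqref{upper}.

\subsection{The first part}
\begin{lemma}\label{first}
On $D_1$ we have
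$$N_1(g)=\frac{\lambda^{10}}{S_{300}}\sum_{a\neq0}\rho_m(a)F\Big(\frac a{S_{300}}\Big)+O\Big(\frac{\lambda^{10}}{S}m^{-1-\delta}\Big).$$
\end{lemma}

\begin{proof}
If $S<m^{199/200}$, this follows from \eqref{rho} and \eqref{upper}. So assume that $S\geq m^{199/200}$, and fix $a_{300}=a\neq0$.

For a piece $\varpi$ at $p$, let $\sigma_p(\varpi)$ be the proportion of the hyperplane $a_{300}=a$ in $V(\F_p)$ that lies in the reduction of $\varpi$. Let $K_p(\varpi)$ be the space of vectors with $a_{300}=0$ that are parallel to this reduction. We claim that, for every nonzero linear form $\xi$ on $\{a_{300}=0\}\subset V(\F_p)$,
\begin{equation}\label{pieces}
\sum_\varpi\sigma_p(\varpi)\ll\frac{(a,p)}{p^2},\qquad\sum_{\varpi:\ \xi(K_p(\varpi))=0}\sigma_p(\varpi)\ll\frac{(a,p)}{p^3}.
\end{equation}
There are $O(p^7)$ pieces of the second kind. By scaling, $O((a,p)p^6)$ of them meet the hyperplane, and each of these has $\sigma_p=p^{-9}$. This is acceptable for both sums. A subspace of codimension $c$ has $\sigma_p\leq(a,p)p^{-c}$, which gives the first bound. For the second, we must show that only $O(p)$ lines and $O(p^2)$ flags occur.

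The space $K_p(V_\ell)$ contains $\ell Q$ for every quadratic form $Q$ vanishing at $P_0$. As $\ell$ varies, these products span $\{a_{300}=0\}$. So the lines that occur lie in a proper linear subspace, and there are $O(p)$ of them. Next, $O(p^2)$ flags have $P_0\in\ell$. Any other flag is determined by $\ell$ and the line $\ell'$ joining $P$ to $P_0$, and $K_p(V_{P,\ell})$ contains $x\ell\ell'$, $y\ell\ell'$ and $z\ell\ell'$. Applying $\xi$ gives three bilinear forms in $(\ell,\ell')\in\P^2\times\P^1$, which are not all zero. They have $O(p^2)$ common zeros, and \eqref{pieces} follows.

Expand $\Theta_m$ by choosing one piece for each $p\mid m$, and a residue class modulo the period of $\Phi_2\Phi_3$. The intersection of these sets with the slice is empty or is a coset of a lattice $\Lambda\subset\Z^9$. In the second case, $\Lambda$ lies in the lattice $\Lambda_0\supset m\Z^9$ defined by the spaces $K_p$, and $[\Z^9:\Lambda_0]^{-1}=\sigma:=\prod_{p\mid m}\sigma_p$.

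By Mahler's transference theorem, Lemma \ref{lattice} applies with $W\ll m/|\xi|$, where $\xi$ is a shortest nonzero integral linear form with $\xi(\Lambda_0)\subset m\Z$. We separate the choices of pieces according to whether $|\xi|>m^{1/10}$. Then \eqref{pieces} gives
$$\sum\sigma W\ll(a,m)\,m^{-2+\e}\Big(m^{\frac9{10}}+m\sum_{0<|\xi|\leq m^{1/10}}\frac{\gcd(\xi,m)}m\Big)\ll(a,m)\,m^{-\frac{11}{10}+\e}.$$
Also $(1+W/S)^9\ll m^{9/200}$. So the error on this slice is $O(\lambda^{10}S_{300}^{-1}S^{-1}(a,m)m^{-21/20})$. The integral of $\phi(\lambda^{-1}g^{-1}\cdot f)$ over the slice is $\lambda^{10}S_{300}^{-1}F(a/S_{300})$, because $n$ preserves the slice and $k$ preserves $\phi$. Summing over $0<|a|\ll S_{300}$ completes the proof.
\end{proof}

To integrate the main term, put $F^*(y)=\int_{|y|}^\infty F(x)\,d^\times x$.

\begin{lemma}\label{stirling}
For all $R>0$ we have
$$\sum_{a\neq0}F^*(a/R)=R\int_\R F^*-F(0)\log^+R+O(1).$$
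\end{lemma}

\begin{proof}
Take one of the three sets defining $\phi$. The Zariski closure of its boundary is a proper $\SO_3(\R)$-invariant subvariety. It does not contain the hyperplane $a_{300}=0$, since the rotations of this hyperplane cover $V(\R)$. So some polynomial $Q(a_{300},f')$, where $f'$ denotes the other nine coefficients, vanishes on the boundary but not on the hyperplane.

If exactly one of $(0,f')$ and $(a,f')$ lies in the set, then $Q(0,f')\ll|a|$. For some fixed $\theta>0$, the bounded $f'$ with this property have measure $O(|a|^\theta)$. Hence $F(a)=F(0)+O(|a|^\theta)$.

It follows that $F^*(y)-F(0)\log^+(1/|y|)$ has bounded variation and compact support. Its Riemann sums therefore have error $O(1)$. For the remaining term, Stirling's formula gives $\sum_{a\neq0}\log^+(R/|a|)=2R-\log^+R+O(1)$.
\end{proof}

By invariance under scaling, $\rho_m(a)$ depends only on $(a,q)$. We may thus write $\rho_m(a)=\sum_{d\mid(a,q)}b_d$, where $\sum b_d=\rho_m(0)$ and $\sum|b_d|\ll m^{-2+\e}$. By \eqref{meas1}, the main term of Lemma \ref{first} has integral
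$$c_0\lambda^9\sum_{d\mid q}b_d\int\sum_{a\neq0}F^*\Big(\frac{ad}{\lambda t_*^3}\Big)d\nu.$$
We apply Lemma \ref{stirling} with $R=\lambda t_*^3/d$, noting that $\log^+R=\log\lambda+O(\log d+|\log t_*|)$. Together with \eqref{ints}, this gives a constant $C_m'\ll m^{-2+\e}$ such that
\begin{equation}\label{part1}
\int N_1\,d\mu=C'_m\lambda^{10}-c_0F(0)\rho_m(0)\lambda^9\log\lambda+O(\lambda^9m^{-1-\delta}).
\end{equation}

\subsection{The second and third parts}
Let $\rho'_m(\alpha)$ be the mean of $\Theta_m$, and $F_1(\alpha)$ the integral of $\phi$, on the slice $a_{300}=a_{210}=0$, $a_{201}=\alpha$. Lemma \ref{density} gives $\rho_m'(\alpha)\ll(\alpha,m)m^{-2+\e}$. The expected values of $N_2$ and $N_3$ are
$$\widetilde N_2=\VV_2\,\rho_m(0)F(0),\qquad\widetilde N_3=\lambda^7u^4w^2\sum_{\alpha\neq0}\rho'_m(\alpha)F_1(\alpha u/\lambda).$$
Both are $O(\VV_im^{-2+\e})$.

Apply Lemma \ref{lattice} to each residue class modulo $q$, with $\alpha$ fixed when $i=3$. On $D_i$ this gives $N_i-\widetilde N_i\ll\VV_im^{O(1)}/S$. Taking a weighted geometric mean with \eqref{upper}, we obtain
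$$N_i-\widetilde N_i\ll\VV_i\,m^{-3/2}S^{-\theta}$$
for some absolute $\theta>0$. By \eqref{ints}, we may therefore replace $N_i$ by $\widetilde N_i$, and restrict the integral to $S\geq1$, at a cost of $O(\lambda^9m^{-3/2})$.

For $i=2$ we have $\VV_2=\lambda^9t_1^{-3}$, and the condition $S\geq1$ reads $t_1\geq\lambda^{-2/3}w^{1/3}$. By \eqref{meas1}, the integral of $\widetilde N_2$ is
$$3c_0F(0)\rho_m(0)\lambda^9\int\log^+(t_*\lambda^{2/3}w^{-1/3})\,d\nu.$$
Hence
\begin{equation}\label{part2}
\int N_2\,d\mu=2c_0F(0)\rho_m(0)\lambda^9\log\lambda+O(\lambda^9m^{-3/2}).
\end{equation}

For $i=3$ the condition $S\geq1$ reads $w\leq\lambda$. The region $w\leq1$ contributes $O(\lambda^9m^{-2+\e})$. The region $u\leq1$ contributes $O(\lambda^{8+\e}m^{-2+\e})$, even when it is extended to all $u>0$ with the density \eqref{meas2}. Up to these errors, the integral of $\widetilde N_3$ is
$$\frac{\pi c_0}{\zeta(2)}\lambda^9\log\lambda\sum_{\alpha\neq0}\frac{\rho'_m(\alpha)}{\alpha^2}\int_0^\infty F_1(y)\,y\,dy.$$

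We evaluate the sum and the integral using changes of the variables $y,z$, which act linearly on the pair $(a_{210},a_{201})$. Invariance under $\SO_2(\R)$ gives $F(0)=2\pi\int_0^\infty F_1(y)y\,dy$. By invariance under $\SL_2(\Z)$, the mean of $\Theta_m$ on the forms with $a_{300}=0$ and a given pair of gcd $\alpha$ is $\rho'_m(\alpha)$. Such pairs have density $1/(\zeta(2)\alpha^2)$, so $\sum_{\alpha\neq0}\rho'_m(\alpha)\alpha^{-2}=2\zeta(2)\rho_m(0)$. Therefore
\begin{equation}\label{part3}
\int N_3\,d\mu=c_0F(0)\rho_m(0)\lambda^9\log\lambda+O(\lambda^9m^{-3/2}).
\end{equation}

\subsection{The fourth part}
Fix $a_{201}=\alpha\ne0$ and $a_{030}=\beta\neq0$, so that only the long coefficients vary. The product of their sides is $\lambda^5u^3w^4$. The slice contributes only when $u\ll\lambda/|\alpha|$ and $w\ll\lambda u/|\beta|$, and over this range
\begin{equation}\label{weier}
\iint\lambda^5u^3w^4\,(uw)^{-2}d^\times u\,d^\times w\ll\frac{\lambda^{10}}{|\alpha|^3\beta^2}.
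\end{equation}
If $p\nmid\alpha\beta$, every form in the slice reduces to a Weierstrass cubic, which is geometrically irreducible. So we may assume that $m\mid\alpha\beta$.

For $p\mid m$, cut the pieces into residue classes modulo $p$. By Lemma \ref{density}, this expresses $\Psi_p$ on the slice by $O(p^5)$ cosets. Call $p$ \emph{simple} if $p\nmid\alpha$ and $p^2\nmid\beta$. For simple $p$ we can do better.

In that case the piece $V_{\{z=0\}}$ contains the whole slice, and we leave it uncut. The point $P_0$ is smooth on every reduction, so no piece of the second kind meets the slice. Nor does any $V_{P,\{z=0\}}$, because $f(x,1,0)=\beta$ is not divisible by $p^2$. The other pieces meet the slice only over residues $zQ$ with $Q$ a singular conic. There are $O(p^4)$ such residues, of which $O(p^2)$ are nonreduced. So for simple $p$ we need the whole slice and $O(p^4)$ cut cosets.

Now apply Lemma \ref{lattice} with $S=\lambda$ and $\Lambda_0=m'\Z^5$, where $m'$ is the product of the primes at which a cut coset is chosen. The error on the slice is
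$$O\Big(\lambda^5u^3w^4\cdot\frac{m^{5\eta+\e}}{\lambda}\prod_{p\mid m,\ p\text{ not simple}}p\Big).$$
We integrate by \eqref{weier} and sum over $\alpha,\beta$. Each $p\mid m$ contributes a factor $O(p^{-2}+p\cdot p^{-3}+p\cdot p^{-4})$ to the sum, so the total error is $O(\lambda^9m^{-2+6\eta})$.

The main term on the slice is
$$\rho''_m(\alpha,\beta)\,\lambda^5u^3w^4\,F_2\Big(\frac{\alpha u}\lambda,\frac{\beta w}{\lambda u}\Big).$$
Here $F_2$, the integral of $\phi$ over a slice, is bounded and compactly supported. The mean $\rho''_m(\alpha,\beta)$ is $O(m^{-2+\e}(\alpha,m)(\beta,m)^2)$ by Lemma \ref{density}. Sum over $\alpha,\beta$ and integrate over all $u,w>0$ with the density \eqref{meas2}. The substitution $(u,w)\mapsto(\lambda u,\lambda^2w)$ shows that the result is exactly $C''_m\lambda^{10}$, and \eqref{weier} shows that $C''_m\ll m^{-2+\e}$.

The true density differs from \eqref{meas2} only where $\min(u,w)\leq1$. The sum of $|\rho''_m|$ over the relevant $\alpha,\beta$ is $O(m^{-1+\e}S_{201}S_{030})$. So this region contributes
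$$\ll m^{-1+\e}\lambda^7\iint_{\substack{u\ll\lambda,\ w\ll\lambda u\\ \min(u,w)\le1}}uw\,d^\times u\,d^\times w\ll m^{-1+\e}\lambda^8.$$
Since $m\leq M$, we conclude that
\begin{equation}\label{part4}
\int N_4\,d\mu=C''_m\lambda^{10}+O(\lambda^9m^{-1-\delta}).
\end{equation}
Proposition \ref{uniform} is the sum of \eqref{part1}, \eqref{part2}, \eqref{part3} and \eqref{part4}.

\section{Sieving to Selmer groups}

\subsection{Removing the large moduli}
Put $Z=\lambda^{\eta/2}$.

\begin{lemma}\label{tail}
There are $O(\lambda^9)$ $\Gamma$-orbits of nonsingular $f\in V(\Z)$ with $H(f)<X$ for which the product of the primes $p>Z$ with $f\bmod p\in Y(\F_p)$ exceeds $M$.
\end{lemma}

\begin{proof}
Stabilizers are bounded, so we may count by the integral in \eqref{avg}. In parts $1,2,3$ we apply Lemma \ref{geosieve}, taking $x_1=a_{300},a_{210},a_{201}$ respectively. The integrand is then $O(\VV_i/S)$, and \eqref{ints} gives the bound. In part $4$ we must have $|\alpha\beta|>M$. By \eqref{weier}, this part contributes $O(\lambda^{10}/M)$.
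\end{proof}

We now truncate an inclusion--exclusion, as in \cite{BBP}. The passage below to models with reducible reduction follows the approach to uniformity estimates in \cite{BS3} and \cite{geo}.

\begin{proposition}\label{trunc}
We have $\Sigma(X)=\sum_{m\leq M}T(\Theta_m)+O(\lambda^9)$.
\end{proposition}

\begin{proof}
Only orbits $\OO$ having a model at every prime contribute to either side. For these, put
$$N(\OO)=\frac{e_2(\OO)e_3(\OO)}{|\Stab\,\OO|}\prod_{p\geq5}n_p(\OO),\qquad\psi_p(\OO)=\frac{e_p(\OO)}{n_p(\OO)}-1,\qquad\psi_m=\prod_{p\mid m}\psi_p.$$
By \eqref{exact}, we have $\Orb(\Psi_p,\OO)=n_p\psi_p$. So \eqref{locglob} and \eqref{sigma} give
$$T(\Theta_m)=\sum_\OO N(\OO)\psi_m(\OO),\qquad\Sigma(X)=\sum_\OO N(\OO)\sum_m\psi_m(\OO).$$
Let $m(\OO)$ be the product of the primes $p\geq5$ with $\psi_p(\OO)\neq0$. At such a prime we have $-1\leq\psi_p\leq-\frac12$. Since $\Psi_p$ is supported over $Y$, some model has reduction in $Y$. In particular $m(\OO)$ divides $\Delta(\OO)$. We must bound $\sum_\OO N(\OO)|r(\OO)|$, where
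$$r(\OO)=\sum_{m>M}\psi_m(\OO)\ll\lambda^\e.$$

First consider the orbits for which $m(\OO)$ has a divisor in $(M/Z,M]$. The sign of $\psi_m$ depends only on $m$. By Proposition \ref{uniform}, these orbits therefore contribute
$$\ll\lambda^\e\sum_{M/Z<m\leq M}|T(\Theta_m)|\ll\lambda^{9-\eta/2+\e}+\lambda^{9-\delta+\e}\ll\lambda^9.$$

Now suppose that there is no such divisor. Write $m(\OO)=m'm''$, where $m''$ is the product of the prime factors exceeding $Z$. There are $O(1)$ of these. If $d\mid m''$ and $d\leq M$, then $dm'\leq M$, since multiplying by the primes of $m'$ one at a time cannot jump over $(M/Z,M]$. Hence
$$r(\OO)=\sum_{d\mid m'',\ d>M}\psi_d(\OO)\prod_{p\mid m'}(1+\psi_p(\OO)).$$
This is $O(1)$, and it vanishes unless $m''>M$.

We claim that for $p\mid m''$, at least a quarter of the models have reduction in $Y$. Let $L$ be a model whose reduction is not in $Y$. It is not the only model, so by Lemma \ref{euler} it is adjacent to another one, carrying a form $f'$. The reduction on $L$ contains no line. So $L$ is the sublattice of index $p$ given by a line dividing $f'\bmod p$, and in suitable coordinates the form on $L$ is $p^{-1}f'(x,y,pz)$. If $p$ divided $f'$, this would reduce to a binary form, which lies in $Y$. Hence $f'\bmod p$ is a nonzero element of $Y$. It has at most three linear factors, so it arises from at most three models $L$. This proves the claim.

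The identity \eqref{locglob} holds orbit by orbit. So the claim bounds $N(\OO)$ by a constant times the number of $\Gamma$-orbits in $\OO\cap V(\Z)$ that lie in $Y$ modulo every $p\mid m''$. By Lemma \ref{tail}, the remaining orbits contribute $O(\lambda^9)$.
\end{proof}

We insert Proposition \ref{uniform} into Proposition \ref{trunc}. Completing the sums over $m$ costs $O(\lambda^{10+\e}/M)$. For some constant $C$, we obtain
\begin{equation}\label{almost}
\Sigma(X)=C\lambda^{10}+2c_0F(0)\Big(\prod_p\int_{a_{300}=0}\Phi_p\Big)\lambda^9\log\lambda+O(\lambda^9).
\end{equation}
The number $|{\mathcal E}_X|$ is a constant times $\lambda^{10}$, up to $O(\lambda^6)$. The average size of the $3$-Selmer group is $4$ by \cite[Theorem 1]{BS3}. Hence $C\lambda^{10}=4|{\mathcal E}_X|+O(\lambda^6)$.

\subsection{Computing the constant}
For a place $v$ and a nonsingular $f\in V(\Q_v)$, let $\Omega_v(f)$ be the volume of the $\Q_v$-points of the curve $f=0$ with respect to its residue differential. This differential is preserved by $G$ and by translations. So for soluble $f$ with invariants $A,B$,
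$$\Omega_v(f)=\Omega_v(A,B):=\int_{E_{A,B}(\Q_v)}\Big|\frac{dx}{2y}\Big|.$$
The groups $\SO_3(\R)$ and $G(\Z_p)$ act transitively on $\P^2(\R)$ and $\P^2(\Q_p)$, which have volumes $2\pi$ and $1+p^{-1}+p^{-2}$. Integrating in two ways over the pairs $(f,P)$ with $f(P)=0$ gives
$$F(0)=\frac1{2\pi}\int_{V(\R)}\phi\,\Omega_\infty,\qquad\int_{a_{300}=0}\Phi_p=\frac1{1+p^{-1}+p^{-2}}\int_{V(\Z_p)}\Phi_p\,\Omega_p.$$

We next use the change of variables of \cite{BS3}. Let $\omega$ be a generator of the invariant top-degree forms on $G$ over $\Z$. The map $(g,A,B)\mapsto g\cdot f_{A,B}$ pulls the volume form of $V$ back to $J\,\omega\wedge dA\wedge dB$. Here $J$ is a nonzero rational constant, since it is a polynomial in $A,B$ of weight $10-4-6=0$. Thus, for an integrable function $\Theta$,
$$\int_{V(\Q_v)}\Theta=|J|_v\iint\sum_f\frac1{|\Stab(f)|}\int_{G(\Q_v)}\Theta(g\cdot f)\,|\omega|\ dA\,dB,$$
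where $f$ runs over representatives for the $G(\Q_v)$-orbits with invariants $A,B$.

By Theorem \ref{param}(a), the sum of $1/|\Stab(f)|$ over the soluble orbits is
$$\frac{|E(\Q_v)/3E(\Q_v)|}{|E(\Q_v)[3]|}=|3|_v^{-1}.$$
With respect to $\omega$, the volume of $\Gamma\backslash G(\R)$ is $3\zeta(2)\zeta(3)$, and the volume of $G(\Z_p)$ is $(1-p^{-2})(1-p^{-3})$. By \eqref{exact} and the product formula,
$$F(0)\prod_p\int_{a_{300}=0}\Phi_p=\frac{3\,\overline\Omega}{2\pi}\prod_p\frac1{1+p^{-1}+p^{-2}}\iint_{U_p}\Omega_p(A,B)\,dA\,dB.$$

Consider the integral of $\Omega_p$ over all of $\Z_p^2$. The integral points contribute the volume of $\{(x,y,A)\in\Z_p^3\}$, which is $1$. The formal group contributes $p^{-1}$. Since $\Omega_p(p^4A,p^6B)=p\,\Omega_p(A,B)$, the integral over $U_p$ is $(1+p^{-1})(1-p^{-9})$. The Euler product above is therefore $\zeta(3)/(\zeta(2)\zeta(9))$, and the second term of \eqref{almost} equals
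$$\frac{4\pi}{3\zeta(3)}\cdot\frac{3\,\overline\Omega}{2\pi}\cdot\frac{\zeta(3)}{\zeta(2)\zeta(9)}\,\lambda^9\log\lambda=\frac{\overline\Omega}{\pi^2\zeta(9)}X^{\frac34}\log X.$$
This completes the proof of Theorem \ref{main}.

\end{document}
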